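# A Proof of the Berry–Robnik Law for Periodically Pulsed Spins with Dilute Impurities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quasi-energies of a periodically pulsed spin whose classical phase space is mixed. We add random impurities of radius $\delta$, placed uniformly on the sphere without regard to the dynamics, whose total area tends to zero. Suppose their number is large compared with $\delta^{-1}$ and small compared with $\delta^{-1}\log\delta^{-1}$. We prove that in the semiclassical limit the KAM circles then contribute a Poisson process, and each chaotic sea enclosed by KAM circles contributes a random matrix process. These processes are independent, and their densities are the classical areas. When the regions fill the sphere, the spacing distribution of a single Floquet operator converges in probability to the Berry–Robnik formula. Systems with two regular polar caps show that both scales are sharp. At the upper one the caps are flooded according to an explicit law.

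## 1 Introduction

The local statistics of a quantum spectrum are expected to reflect the classical motion. Integrable motion should give Poisson statistics [1], and chaotic motion those of random matrices [2]. For systems in which both occur, Percival proposed to divide the levels into a regular and an irregular class [3]. Berry and Robnik [4] surmised that the classes are independent and are weighted by phase space volume. The probability that an interval of $L$ mean spacings contains no level is then

$$E(L)=e^{-\rho_0L}\prod_{j\ge1}E_\beta(\rho_jL),\tag{1}$$

and the spacing density is $E''$. Here $\rho_0$ is the regular fraction of phase space, $\rho_1,\rho_2,\dots$ are the chaotic fractions, and $E_\beta$ is the gap probability of the GOE ($\beta=1$) or GUE ($\beta=2$). Prosen and Robnik observed (1) numerically [5]. Jacquod and Amiet [6] did so for a pulsed spin of magnitude $s=500$, and also examined the two classes separately.

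Rigorous work has treated parts of this picture. The division of the eigenstates is studied in [7, 8]. For integrable systems there are theorems on pair correlation [9, 10], and Poisson limits for random lattice point models [11]. For chaotic maps, Zirnbauer proposed to average over operators with a common classical limit [12]. For random perturbations of Anosov systems, Moy recently proved random matrix fluctuations on scales much larger than the mean spacing [13]. We know of no published proof of (1), with both kinds of weight positive, that starts from a classical dynamics, with or without randomness.

In this paper we give such a proof for pulsed spins with dilute impurities. The impurities have the same law everywhere. The dynamics alone determines which levels become Poissonian, which repel, and in what proportions.

**The spin.** Let $s$ be an integer and $\mu$ the normalized area on the unit sphere. With $|x\rangle$ the spin coherent states, put

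$$\mathrm{Op}(f)=(2s+1)\int f(x)\,|x\rangle\langle x|\,d\mu(x).$$

A Toeplitz operator is $\mathrm{Op}(f_s)+O(s^{-\infty})$, where $f_s\sim\sum_{n\ge0}s^{-n}f_n$ in $C^\infty$. The Floquet operator $U$ is any finite product of fixed-time propagators of equations $i\dot\psi=sH(t)\psi$, with $H(t)$ self-adjoint, Toeplitz and smooth in $t$. Its classical map is denoted $\Phi$. We consider three symmetry classes.

- (a) No symmetry is imposed. Then $\beta=2$ and $G$ is the trivial group.
- (b) $U$ is a symmetric matrix in the $\mathbf s_z$ basis. Then $\beta=1$ and $G$ is generated by the reflection $y\mapsto-y$, which conjugates $\Phi$ to $\Phi^{-1}$.
- (c) In addition, $U$ commutes with the half-turn $\Theta$ about the $z$ axis. We add the half-turn to $G$ and restrict all operators to the sector $\Theta=1$.

The dimension of the space is $N$. The operator of [6],

$$U=e^{-i\kappa\mathbf s_z}\exp\Big(-\frac{19i}{4s}(\mathbf s_z^2-\mathbf s_x^2)\Big),\qquad1.05\le\kappa\le1.15,\tag{2}$$

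belongs to class (c) after conjugation by $e^{i\kappa\mathbf s_z/2}$.

**The impurities.** Take a Poisson set of centres with intensity $(\omega/\delta)\mu$. Let $C$ be the union of the closed discs of angular radius $\delta$ about the centres and their images under $G$. The *impurities* $C_a$ are the $G$-orbits of the connected components of $C$.

Let $P_a$ be the spectral projector of $\mathrm{Op}(1_{C_a})$ for $[\frac12,1]$. On its range, take a matrix $w_a$ from the COE if $\beta=1$ (the projector is then real), and from the CUE if $\beta=2$. These matrices are independent. Set

$$W_a=w_a+1-P_a,\qquad U'=U\prod_aW_a,\tag{3}$$

with the factors in any order. The rank of $U'-U$ is at most $(\mu(C)+o(1))N$, and $\mathbb E\mu(C)\le\omega\delta$. We always assume $\omega\delta\to0$, so that the perturbation disappears from the classical limit.

**The results.** Write the eigenvalues of $U'$ as $e^{-i\lambda}$, with $\lambda$ running over all real representatives. For $\theta$ uniform in $[0,2\pi)$, let $\Xi$ be the point process of the numbers $N(\lambda-\theta)/2\pi$. We test it with the functions

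$$\mathcal G(\xi)=\prod_{i=1}^ku_i^{\xi(J_i)},$$

where $u_i\in[0,1]$, the $J_i\subset(0,L]$ are disjoint intervals, and $\xi(J)$ counts the points in $J$.

Let $\rho_0$ be the area of the union of the KAM circles of $\Phi$, and let $\rho_1,\rho_2,\dots$ be the areas of its enclosed chaotic seas. Section 2 defines these terms. Put $\rho_*=1-\sum_{j\ge0}\rho_j$. In particular, $\rho_*=0$ whenever the complement of the KAM circles is a single sea, however complicated its boundary.

Let $\mathrm{Sine}_\beta(\rho)$ be the local limit of the circular ensemble, scaled to density $\rho$. Let $\Xi_{BR}$ be the independent superposition of a Poisson process of density $\rho_0$ and the processes $\mathrm{Sine}_\beta(\rho_j)$, $j\ge1$.

**Theorem 1.** *Suppose that $\omega\to\infty$ and $\omega/\log\delta^{-1}\to0$ as $\delta\to0$. For every $U$ and every $\mathcal G$,*

$$\limsup_{\delta\to0}\ \limsup_{s\to\infty}\ \big|\mathbb E\,\mathcal G(\Xi)-\mathbb E\,\mathcal G(\Xi_{BR})\big|\le\rho_*L.\tag{4}$$

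*If $\rho_*=0$, one can let $\delta=\delta(s)$ tend to zero so slowly that $\Xi$ converges in law to $\Xi_{BR}$. The fraction of the normalized spacings of $U'$ that exceed $L$ then converges in probability to $-E'(L)$, with $E$ given by (1).*

To test the range of $\omega$ we use an idealization of the phase portrait of [6]. Let $\vartheta$ be the polar angle and $0<\vartheta_0<\pi/2$. In a *two-cap system*, $\Phi$ rotates each parallel in the caps $\vartheta<\vartheta_0$ and $\vartheta>\pi-\vartheta_0$. The rotation number is Diophantine for almost every parallel, and the belt between the caps is a sea. Its area is $\cos\vartheta_0$.

**Theorem 2.** *(i) For a two-cap system, suppose that $\omega\to\infty$ and $\omega/\log\delta^{-1}\to c\in[0,\infty]$. Then the conclusions of Theorem 1 hold with the weights*

$$\rho_1=\max\Big\{\cos\vartheta_0,\ \sqrt{(1-c^{-2})_+}\Big\},\qquad\rho_0=1-\rho_1,\qquad\rho_*=0.\tag{5}$$

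*(ii) There are two-cap systems for which (1) fails when $\omega\to0$, and in particular when there are no impurities.*

Several tools come from earlier work. Quantization by a scattering matrix is due to Doron and Smilansky and to Bogomolny [14]. Berkolaiko and Winn compared its eigenphases with the true levels for quantum graphs [15], and its mean time delay obeys the quantum Kac formula of [16]. We bound close pairs of levels by the argument of Combes, Germinet and Klein for Minami's estimate [17]. Our normal form is of the kind used for KAM quasimodes [18]. Flooding of islands by tunnelling, a different mechanism from ours, is studied in [19].

Section 2 contains the classical geometry. In Section 3 we show that KAM circles which miss the impurities split $U'$ into blocks, and prove equidistribution inside the blocks. Section 4 treats the irregular levels, the regular levels and the complete spectrum. Section 5 concludes.

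## 2 Classical model

*Invariant* will mean invariant under both $\Phi$ and $G$.

A *KAM circle* is a smooth simple closed curve that is preserved by some power $\Phi^q$, and on which $\Phi^q$ is smoothly conjugate to a Diophantine rotation. Two KAM circles are equal or disjoint, since they are minimal sets of a common power of $\Phi$. Their union $R$ is an analytic set, hence measurable, and $\rho_0=\mu(R)$. A KAM circle is *thick* if, in each of its one-sided collars, the KAM circles going round the collar fill a positive area.

A *cell* is an invariant open set, equal to the interior of its closure, whose boundary consists of finitely many KAM circles. It is thick if these circles are. Up to boundaries, the cells form a Boolean algebra, and so do the thick cells.

A *sea* is the union of the $G$-images of an ergodic component of $\Phi$ of positive area. A cell contains almost all or almost none of a given sea. A sea $Z$ is *enclosed* if it is contained, up to a null set, in thick cells of area arbitrarily close to $\mu(Z)$.

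We use the following observation twice. Let $\gamma$ be a KAM circle with $q$ as above, and let $\gamma'$ be a KAM circle going round a thin collar of $\gamma$. Then the annulus between them is $\Phi^q$-invariant. Indeed, the annulus and its image lie on the same side of $\gamma$, and their other boundaries are equal or disjoint. They are therefore nested, and they have equal area. Consequently the annulus has finitely many images under $\Phi$ and $G$, and their union shrinks to the orbit of $\gamma$ as the collar shrinks.

**Lemma 1.** *For every $\varepsilon>0$ there are finitely many disjoint thick cells, each of area less than $\varepsilon$, whose union differs from $R$ by area less than $\varepsilon$.*

*Proof.* By separability, there are countably many annular charts such that every smooth simple closed curve is a 1-Lipschitz graph in one of them. In one chart, the KAM circles that are such graphs are totally ordered. Label each by the area below it. Graphs with nearby labels are uniformly close.

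Restrict $\mu$ to the union of these graphs and take its image under the labelling. This measure has no atoms. So, for almost every label, all intervals immediately to its left and right have positive measure. Hence almost every point of $R$ lies on a thick circle that is a limit of thick circles from both sides.

Choose an open $O\supset R$ with $\mu(O\setminus R)<\varepsilon/2$. By the observation, each such circle lies in a thick cell of area less than $\varepsilon$ contained in $O$. Countably many of these cells cover almost all of $R$. Keep finitely many that cover all but $\varepsilon/2$ of it, and make them disjoint. ∎

A cell of area less than $\mu(Z)$ contains almost none of the sea $Z$. Lemma 1 thus shows that seas meet $R$ in null sets. It also shows that if the complement of $R$ is a single sea, that sea is enclosed.

Call a finite partition of the sphere into cells *admissible* if all boundaries miss $C$. Each impurity then lies in one cell.

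**Lemma 2.** *(i) Let $\omega\to\infty$. The area of the points of $R$ whose forward orbit misses $C$ tends to zero in probability. For every sea $Z$, $\mu(Z\cap C)>0$ with probability tending to one.*

*(ii) Let $\omega/\log\delta^{-1}\to0$, and fix a finite partition into thick cells and $\varepsilon>0$. With probability tending to one, it can be made admissible by changing each cell by area less than $\varepsilon$.*

*Proof.* (i) The open $\delta$-neighbourhood of a KAM circle $\gamma$ has area at least $c_\gamma\delta$. It contains a centre with probability at least $1-e^{-c_\gamma\omega}$, and then every orbit on $\gamma$ enters $C$. Apply dominated convergence. For a sea, it suffices that one centre be a density point of $Z$.

(ii) Fix a thick circle and a one-sided collar. We show that, with probability tending to one, some KAM circle going round the collar has its whole orbit outside $C$.

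For $x$ on such an orbit, let $\Gamma_x$ be that orbit under $\Phi$ and $G$. It is a finite union of circles. Its invariant probability $\nu_x$ has a positive continuous density with respect to length. Write $\Gamma_x^\delta$ for its closed $\delta$-neighbourhood and $B(y,\delta)$ for a disc. By thickness, there are a constant $K$ and an invariant set $\mathcal F$ of such points, of positive area, on which

$$\mu(\Gamma_x^\delta)\le K\delta,\qquad\nu_x(B(y,\delta))\ge\delta/K\qquad(y\in\Gamma_x,\ \delta\le1).$$

Put $v(y)=\mu\{x\in\mathcal F:y\in\Gamma_x^\delta\}$. The ergodic theorem gives

$$\delta^2\ge\mu(B(y,2\delta)\cap\mathcal F)=\int_{\mathcal F}\nu_x(B(y,2\delta))\,d\mu(x)\ge v(y)\,\delta/K,$$

so $v\le K\delta$.

Let $X$ be the area of the $x\in\mathcal F$ for which $\Gamma_x^\delta$ contains no centre. Then $\mathbb EX\ge\mu(\mathcal F)e^{-K\omega}$. The events attached to $x$ and $x'$ have covariance at most $(\omega/\delta)\,\mu(\Gamma_x^\delta\cap\Gamma_{x'}^\delta)$. Therefore

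$$\operatorname{Var}X\le\frac\omega\delta\int v^2d\mu\le K^2\omega\delta,\qquad\mathbb P(X=0)\le\frac{K^2\omega\delta\,e^{2K\omega}}{\mu(\mathcal F)^2}\to0.$$

Apply this to a thin inner collar of one circle from each orbit of boundary circles of each cell. Remove the resulting annuli and their images from the cell. By the observation, this leaves cells with nearly the same areas whose boundaries miss $C$. Add the small remainder of the sphere to one of them. ∎

**Clusters.** Let $a(x)$ be the first impurity met by $x,\Phi x,\Phi^2x,\dots$, if there is one. Join impurities $a$ and $b$ when $\{x\in C_a:a(\Phi x)=b\}$ has positive area. The connected classes are called *clusters*. By construction and Poincaré recurrence, the cluster of $a(x)$ is almost everywhere a $\Phi$-invariant function.

An invariant set $Z$ of positive area is *linked* if its periodic points form a null set and $a(x)$ belongs to one fixed cluster for almost every $x\in Z$. A sea with $\mu(Z\cap C)>0$ is linked. Indeed, the cluster is constant on each of its ergodic components, and an impurity that meets one component in positive area meets them all, being $G$-invariant.

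**Examples.** For the operator (2), the linearization of $\Phi$ at one of the poles has trace

$$2\cos\kappa\cos\tfrac{19}{\sqrt2}-\tfrac3{\sqrt2}\sin\kappa\sin\tfrac{19}{\sqrt2}.$$

In the stated range of $\kappa$ this is strictly decreasing and lies in $(-2,0)$. The pole is thus elliptic, with Diophantine rotation number for almost every $\kappa$. By Herman's theorem [20], such a point is accumulated by KAM circles of positive total area. So (4) holds for (2) with $\rho_0>0$, for almost every $\kappa$.

Two-cap systems exist in all three classes. Cut the belt along meridians into one, two or four rectangles permuted by $G$. On one rectangle place Katok's Bernoulli map, generated by a smooth time-dependent Hamiltonian that is flat at the boundary [21]. Extend this Hamiltonian by the symmetries, reversing time under reflections. Finally, add a smooth function of $\mathbf s_z/s$ supported in the caps, whose rotation number is Diophantine for almost every parallel.

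## 3 Semiclassical approach

We use the standard calculus of Toeplitz operators [22].

- Products of Toeplitz operators are Toeplitz. Their symbols are given by bidifferential operators, with leading term the ordinary product. The remainders are uniform on bounded sets of $C^\infty$.
- A smooth function of a self-adjoint Toeplitz operator is Toeplitz, with the corresponding leading symbol.
- (Egorov's theorem.) $U^*\mathrm{Op}(f)U$ is Toeplitz, with leading symbol $f\circ\Phi$ and all symbols supported in $\Phi^{-1}(\operatorname{supp}f)$.

Put $\tau=N^{-1}\mathrm{Tr}$ and $\|X\|_2^2=\tau(X^*X)$. Approximation in $L^2$ gives, for bounded measurable $f,g$,

$$\mathrm{Op}(f)\mathrm{Op}(g)=\mathrm{Op}(fg)+o(1),\quad U^*\mathrm{Op}(f)U=\mathrm{Op}(f\circ\Phi)+o(1),\quad\tau(\mathrm{Op}(f))\to\int f\,d\mu,\tag{6}$$

with errors in $\|\cdot\|_2$. In particular $P_a=\mathrm{Op}(1_{C_a})+o(1)$. In class (c) we apply (6) only to functions and sets that are symmetric under the half-turn. It holds in the even sector because $\mathrm{Tr}(\Theta\,\mathrm{Op}(f))=o(s)$.

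In Lemmas 3–6, the set $C$ and an admissible partition $\{A_j\}$ are fixed, and $s\to\infty$.

**Lemma 3.** *There are orthogonal projectors $\Pi_j$ with sum 1 such that*

$$[U,\Pi_j]=O(s^{-\infty}),\qquad\Pi_j\mathrm{Op}(f)=\mathrm{Op}(f)+O(s^{-\infty})\quad\text{for }f\in C_c^\infty(A_j).$$

*They are real if $\beta=1$, and commute with $\Theta$ in class (c).*

*Proof.* We work in the full spin space.

*Step 1: normal form at one circle.* Let $\gamma$ be a boundary circle, bounding a disc $\Delta$. In Steps 1 and 2 we replace $U$ by a power, so that $\Phi\gamma=\gamma$. "Flat" means vanishing to infinite order on $\gamma$.

The Birkhoff normal form at a Diophantine circle [18, 20] gives a smooth function $I$ with $I\circ\Phi-I$ flat. We may take $I<0$ in $\Delta$, $I>0$ outside $\overline\Delta$, and $dI\ne0$ on $\gamma$.

Every real smooth $f$ can be written as

$$f=g-g\circ\Phi+h(I)+\text{flat}.\tag{7}$$

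To see this, use coordinates $(\phi,I)$ in which $\Phi$ acts on $\gamma$ by $\phi\mapsto\phi+\alpha$. A leading term $I^nf_n(\phi)$ is removed by solving $f_n(\phi)=g_n(\phi)-g_n(\phi+\alpha)+h_n$ with $h_n$ constant. The Diophantine condition gives a smooth solution. Induction on $n$ and Borel's lemma give (7).

Start from $\hat I=\mathrm{Op}(I)$ and $F=\mathrm{id}$. Suppose the symbols of $U^*\hat IU-F(\hat I)$ of order less than $n$ are flat, and let $f$ be the symbol of order $n\ge1$. With $g,h$ from (7), add $s^{-n}\mathrm{Op}(g)$ to $\hat I$ and $s^{-n}h$ to $F$. The symbol of order $n$ becomes flat, and the lower ones are unchanged.

Borel summation yields $\hat I$ and an increasing $F=\mathrm{id}+O(1/s)$ such that

$$H_1=U^*\hat IU\qquad\text{and}\qquad H_2=F(\hat I)$$

differ by a Toeplitz operator all of whose symbols are flat.

*Step 2: an almost invariant projector.* Choose $c\in[0,1/s]$ at distance at least $s^{-3}$ from both spectra. Let $H$ be $H_1$ or $H_2$, with leading symbol $p$. Let $(H-c)\psi=\lambda\psi$ with $\lambda\le0$ and $\|\psi\|=1$.

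If a smooth $f$ vanishes on $\Delta$, then $f/(p-\lambda)$ is bounded in $C^\infty$, uniformly in $\lambda$. For every $n$ the product formula gives

$$0=\mathrm{Op}\Big(\frac f{p-\lambda}\Big)(H-c-\lambda)\psi=\mathrm{Op}(f)\psi+s^{-1}\mathrm{Op}(f')\psi+O(s^{-n}),$$

where $f'$ again vanishes on $\Delta$ and is bounded in $C^\infty$. Iterating, we get $\mathrm{Op}(f)\psi=O(s^{-\infty})$. The same holds if $\lambda\ge0$ and $f$ vanishes outside $\Delta$.

A flat symbol is the sum of a smooth symbol vanishing on $\Delta$ and one vanishing outside $\Delta$. Let $\psi_1,\psi_2$ be eigenvectors of $H_1,H_2$ whose eigenvalues $\lambda_1,\lambda_2$ lie on opposite sides of $c$. Each of the two parts annihilates one of these vectors up to $O(s^{-\infty})$, so

$$(\lambda_1-\lambda_2)\langle\psi_1,\psi_2\rangle=\langle\psi_1,(H_1-H_2)\psi_2\rangle=O(s^{-\infty}).$$

Hence $1_{H_1<c}=1_{H_2<c}+O(s^{-\infty})$, and these two projectors have equal rank.

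Put $\Pi_\gamma=1_{\hat I<c}$. The first projector is $U^*\Pi_\gamma U$. The second is $1_{\hat I<F^{-1}(c)}$, which is nested with $\Pi_\gamma$ and has the same rank, so it equals $\Pi_\gamma$. Thus $[U,\Pi_\gamma]=O(s^{-\infty})$.

*Step 3: all the circles.* Let $\chi$ be locally constant off the boundary circles. Say that a bounded sequence $X$ *represents* $\chi$ if $X\mathrm{Op}(f)$ and $\mathrm{Op}(f)X$ both equal $\mathrm{Op}(\chi f)+O(s^{-\infty})$, for every smooth $f$ vanishing near the circles. By Step 2, $\Pi_\gamma$ represents $1_\Delta$.

The function $\chi=\sum_jj\,1_{A_j}$ is a polynomial in the indicators of the discs. It is therefore represented by a Hermitian operator that commutes with some $U^q$ up to $O(s^{-\infty})$. Average this operator over conjugation by $1,U,\dots,U^{q-1}$, and then over complex conjugation and $\Theta$ when the class requires it. By Egorov's theorem, the result $X$ still represents $\chi$. It commutes with $U$ up to $O(s^{-\infty})$; for $\beta=1$ we use $\overline U=U^{-1}$.

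Cut the spectrum of $X$ at one point of each interval $(j+\frac14,j+\frac34)$, chosen at distance at least $s^{-2}$ from the spectrum. Let $\Pi_j$ be the resulting spectral projectors. The commutator bound follows from the contour formula for $\Pi_j$. The other assertion follows from $(X-j)\mathrm{Op}(f)=O(s^{-\infty})$. ∎

**Reduction to blocks.** We have $P_a=\mathrm{Op}(1_{C_a})X$ with $\|X\|\le2$, and coherent states at distance $d$ have overlap $\cos^{2s}(d/2)$. So $P_aP_b=O(s^{-\infty})$ for $a\ne b$, and $(1-\Pi_j)P_a=O(s^{-\infty})$ for $C_a\subset A_j$.

Take orthonormal bases of the ranges of the $P_a$, real if $\beta=1$. Project them by the appropriate $\Pi_j$ and orthonormalize. Also replace $U$ by the unitary polar factor of $\sum_j\Pi_jU\Pi_j$, which is symmetric if $U$ is. These changes move $U'$, and hence its levels, by $O(s^{-\infty})$. They preserve (6) and change $\mathbb E\,\mathcal G(\Xi)$ by $o(1)$.

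We may thus assume that the $P_a$ are mutually orthogonal and that $U'$ is a direct sum of *independent* blocks. The block of a cell $A$ has dimension $(\mu(A)+o(1))N$.

Next we need asymptotic freeness [23]. Let $w$ be a CUE or COE matrix of size $m\to\infty$, independent of matrices $X_i$ of bounded norm. If $l\ge1$, the integers $n_i$ are nonzero and $X_1,\dots,X_{l-1}$ are traceless, then

$$m^{-1}\mathrm{Tr}(X_0w^{n_1}X_1\cdots X_{l-1}w^{n_l})\to0\quad\text{in probability.}$$

For the COE this uses its invariance under orthogonal conjugation. Splitting arbitrary matrices into scalar and traceless parts, we see that the normalized traces of

$$X_0wX_1w\cdots X_lw\qquad\text{and}\qquad X_0w\cdots X_lw\;f\;w^*X_1'w^*\cdots X'_{l'}w^*\tag{8}$$

tend to zero, provided only that $f$ is traceless. The same holds with $w$ and $w^*$ exchanged.

Put $[X]_n=n^{-1}\sum_{t<n}U'^{-t}XU'^t$. Write $X\sim Y$ if

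$$\lim_{n\to\infty}\limsup_{s\to\infty}\mathbb E\big\|[X-Y]_n\big\|_2=0.$$

This relation is linear, is stable under approximation in $\|\cdot\|_2$, and satisfies $X\sim U'XU'^*$. Let $p_a=P_a/\mu(C_a)$. The next lemma is a form of Shnirelman's theorem [24].

**Lemma 4.** *If $a(x)=a$ on a measurable set $B$, then $\mathrm{Op}(1_B)\sim\mu(B)p_a$. If $a$ and $b$ belong to the same cluster, then $p_a\sim p_b$.*

*Proof.* First let $B\subset C_a$. Let $f$ be the traceless part of $P_a\mathrm{Op}(1_B)P_a$ on the range of $P_a$, so that $f=\mathrm{Op}(1_B)-\mu(B)p_a+o(1)$.

For $t\ge1$, $P_aU'^tP_a$ is a finite sum of words $X_0w_a\cdots X_lw_a$ whose coefficients are independent of $w_a$. By (8), $\mathbb E\,\tau(U'^tfU'^{-t}f)\to0$. Hence $\mathbb E\|[f]_n\|_2^2\le1/n+o(1)$, and $f\sim0$. The corresponding traces for $w_a^*fw_a$ have, after a cyclic permutation, the second form in (8) with $w$ and $w^*$ exchanged. So $w_a^*fw_a\sim0$ as well.

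If $B$ misses $C$, then (6) gives $U'\mathrm{Op}(1_B)U'^*=\mathrm{Op}(1_{\Phi B})+o(1)$. Divide a general $B$ according to the time of first entry into $C$, and move each piece forward into $C_a$. This proves the first assertion.

Now suppose that $B=\{x\in C_a:a(\Phi x)=b\}$ has positive area. Then

$$\mu(B)p_b\sim\mathrm{Op}(1_{\Phi B})\sim U'^*\mathrm{Op}(1_{\Phi B})U'\sim W_a^*\mathrm{Op}(1_B)W_a\sim\mu(B)p_a.\qquad∎$$

## 4 Quantum model

For a cell $A$ of the partition, let $\Xi_A$ be the part of $\Xi$ that comes from its block. Let $g_A(\theta)$ be the expectation of $\mathcal G(\Xi_A)$ over the matrices $w_a$, at fixed $\theta$. We write $\operatorname{av}$ for the average over $\theta$. The norms $\|\cdot\|_{HS}$ and $\|\cdot\|_1$ are the unnormalized Hilbert–Schmidt and trace norms.

### Irregular levels

**Lemma 5.** *Suppose that $A$ contains a linked set $Z$, and put $\eta=\mu(A\setminus Z)$. Then*

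$$\limsup_{s\to\infty}\ \operatorname{av}\big|g_A-\mathbb E\,\mathcal G(\mathrm{Sine}_\beta(\mu(A)))\big|\le12kL\sqrt\eta.$$

*Proof.* We work in the block, of dimension $D$. Choose an impurity $a$ in the cluster of $Z$, and write $P=P_a$, $w=w_a$ and $m=\mathrm{Tr}P$. Write $U'=U_1W_a$, where $U_1$ is independent of $w$. Put $M=(1-P)U_1$, so that $MM^*=1-P$.

*Step 1: almost every state reaches the impurity.* We claim that

$$\limsup_{n\to\infty}\limsup_{s\to\infty}\mathbb E\|M^n\|_2^2\le\eta.\tag{9}$$

Let $M_1=U'(1-P)=U_1MU_1^*$ and $X_t=M_1^{*t}M_1^t$. The $X_t$ are decreasing positive contractions, and

$$X_{t+1}=(1-P)U'^*X_tU'(1-P).$$

For some $1\le t\le n$ we have $\tau(X_t-X_{t+1})\le1/n$. This trace equals $\tau(PU'^*X_tU')$. So both $\|X_t-X_{t+1}\|_2$ and $\|U'^*X_tU'P\|_2$ are at most $n^{-1/2}$, and therefore

$$\|U'^*X_tU'-X_t\|_2\le3n^{-1/2}.$$

By Lemma 4, $H=\mathrm{Op}(1_Z)-\mu(Z)p_a\sim0$. Since $X_tP=0$, for every $l$ we have

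$$\|M^n\|_2^2\le\tau(X_t)\le\eta+\tau(X_tH)+o(1)\le\eta+\|[H]_l\|_2+3l\,\|H\|\,n^{-1/2}+o(1).$$

Take expectations and let $s$, $n$ and $l$ tend to infinity in that order. This proves (9).

*Step 2: the scattering matrix.* Remove the largest $U_1$-invariant subspace annihilated by $P$, and call its dimension $d_0$. On the complement, $M$ has spectral radius less than 1. For $|z|\le1$ define, on the range of $P$,

$$Y(z)=\sum_{t\ge0}z^tM^tP,\qquad\mathcal S(z)=zPU_1Y(z).$$

We have $PY=P$ and $zU_1Y=\mathcal S+(1-P)Y$. It follows that

$$\mathcal S(\zeta)^*\mathcal S(z)-1=(\bar\zeta z-1)\,Y(\zeta)^*Y(z).$$

For $z=e^{i\theta}$, $\mathcal S$ is thus unitary, and $\partial_\theta\mathcal S=i\mathcal SQ$ with $Q=Y^*Y\ge1$.

The equation $zU'\psi=\psi$ is equivalent to $W_a\psi=Yv$ with $w\mathcal Sv=v$. Let $\varphi_j(\theta)$ be analytic eigenphases of $w\mathcal S(e^{i\theta})$, with orthonormal eigenvectors $v_j$. Apart from the $d_0$ removed ones, the levels are the values of $\theta$ at which some $\varphi_j$ crosses $2\pi\mathbb Z$. The speeds are $\varphi_j'=\langle v_j,Qv_j\rangle>0$.

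*Step 3: the time delay.* For $0<r<1$ put $Y_r=Y(re^{i\theta})$ and $Q_r=Y_r^*Y_r$, so that $\|Q_r\|\le(1-r)^{-2}$. Note that

$$\|M^tP\|_{HS}^2=\|M^t\|_{HS}^2-\|M^{t+1}\|_{HS}^2.$$

Parseval's identity then gives $\operatorname{av}\mathrm{Tr}\,Q=D-d_0$ and, for every $n$,

$$\epsilon_r:=N^{-1}(D-\operatorname{av}\mathrm{Tr}\,Q_r)\le1-r^{2n}+\|M^n\|_2^2.$$

By (9), $\limsup_{r\to1}\limsup_s\mathbb E\epsilon_r\le\eta$. Since $(1-r^t)^2\le1-r^{2t}$, we also have $\operatorname{av}\|Y-Y_r\|_{HS}^2\le N\epsilon_r$. Hence

$$d_0\le N\epsilon_r,\qquad\operatorname{av}\|Q-Q_r\|_1\le2N\sqrt{\epsilon_r}.\tag{10}$$

We next show that $\mathrm{Tr}\,Q_r$ is nearly constant. For $z=re^{i\theta}$,

$$h:=\operatorname{Re}\frac{1+zM}{1-zM}=(1-zM)^{-1}(1-r^2MM^*)(1-\bar zM^*)^{-1}\ge Y_rY_r^*.$$

Since $\operatorname{av}h=1$, this gives $\operatorname{av}|\mathrm{Tr}\,h-\mathrm{Tr}\,Q_r|=N\epsilon_r$.

For each $t\ge1$, $\tau(\mathrm{Op}(1_Z)M^t)\to0$ in probability. To see this, expand $M^t$ in the matrices $w_b$. Terms containing some $w_b$ tend to zero by the first form in (8). The remaining term is $\tau(\mathrm{Op}(f)U^t)+o(1)$, with $f$ bounded and supported in $Z$. Since periodic points are null in $Z$, all but an arbitrarily small area of $Z$ is a finite disjoint union of sets $B$ with $B\cap\Phi^tB=\emptyset$. In class (c) they can be taken symmetric under the half-turn. By (6), each contributes $o(1)$.

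Thus $\tau(\mathrm{Op}(1_Z)h)\to\mu(Z)$ in probability, uniformly in $\theta$. The rest of $\tau(h)$ is nonnegative and has average $\eta+o(1)$. We conclude that

$$\mathbb E\operatorname{av}|\mathrm{Tr}\,Q_r-D|\le N(\mathbb E\epsilon_r+2\eta+o(1)).\tag{11}$$

*Step 4: comparison with the circular ensemble.* Condition on $U_1$. If $\beta=2$, then $w\mathcal S$ is a CUE matrix for each $\theta$.

If $\beta=1$, write $U_1=UV^TV$, with $V$ unitary and equal to the identity on the range of $P$. Replacing $U_1$ by its symmetric conjugate $VUV^T$ leaves $\mathcal S$ unchanged, so $\mathcal S$ is symmetric. Write $\mathcal S=\Omega^T\Omega$ with $\Omega$ unitary. Then $w\mathcal S=\Omega^{-1}(\Omega w\Omega^T)\Omega$, and $\Omega w\Omega^T$ is a COE matrix.

In both cases the $v_j$ are, up to order and a fixed unitary map, the columns of a Haar unitary or orthogonal matrix. For such a column, $\langle v,Q_rv\rangle$ has mean $\mathrm{Tr}\,Q_r/m$ and variance at most $2\|Q_r\|^2/m$. Therefore

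$$\mathbb E_w\sum_j|\varphi_j'-D/m|\le\|Q-Q_r\|_1+\sqrt{2m}\,\|Q_r\|+|\mathrm{Tr}\,Q_r-D|.\tag{12}$$

Apart from the removed levels,

$$\Xi_A((0,x])=\sum_j\Big(\Big\lfloor\frac{\varphi_j(\theta+2\pi x/N)}{2\pi}\Big\rfloor-\Big\lfloor\frac{\varphi_j(\theta)}{2\pi}\Big\rfloor\Big).$$

Replace $\varphi_j(\theta+2\pi x/N)$ by $\varphi_j(\theta)+2\pi xD/(Nm)$. The new counting function is exactly that of a circular ensemble of size $m$, scaled to density $D/N$. It converges in law to that of $\mathrm{Sine}_\beta(\mu(A))$ [25].

Multiplying $w$ by a uniform phase preserves its law and all the speeds. Also, $\int_0^1|\lfloor b+u\rfloor-\lfloor b'+u\rfloor|\,du=|b-b'|$. So the expected absolute change in the count is at most

$$\frac1{2\pi}\int_\theta^{\theta+2\pi x/N}\mathbb E\sum_j|\varphi_j'-D/m|\,d\theta'.$$

Average over $\theta$, use (10)–(12), and restore the removed levels. The mean error is at most

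$$x\,\big(2\,\mathbb E\sqrt{\epsilon_r}+2\,\mathbb E\epsilon_r+2\eta\big)+o(1).$$

As $s\to\infty$ and then $r\to1$, its upper limit is at most $6L\sqrt\eta$. The intervals $J_i$ have at most $2k$ endpoints, which gives the lemma. ∎

### Regular levels

A thin cell may contain many clusters. The next estimate needs no information about how they are connected.

**Lemma 6.** *Let $\ell(A)$ be the area of the points of $A$ whose forward orbit misses $C$, and put $\sigma=\sum_i(1-u_i)|J_i|$. Then*

$$\limsup_{s\to\infty}\ \operatorname{av}\big|g_A-e^{-\sigma\mu(A)}\big|\le3L\,\ell(A)+2L^2\mu(A)^2.$$

*Proof.* Write $\ell=\ell(A)$ and put

$$\Lambda=\sum_{C_a\subset A}\mu\{x:a(x)=a\}\,p_a.$$

Then $\tau(\Lambda)\to\mu(A)-\ell$. By Lemma 4, $\Lambda\sim\mathrm{Op}(1_B)$, where $B$ is the set of points of $A$ that reach $C$. Time averaging does not change diagonal elements in an eigenbasis $\psi_i$ of the block. Hence

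$$\mathbb E\sum_i|\langle\psi_i,\Lambda\psi_i\rangle-1|\le N(\ell+o(1)).$$

For an interval $J\subset(0,L]$, let $n=\Xi_A(J)$, and let $\tilde n$ be the same count with weights $\langle\psi_i,\Lambda\psi_i\rangle$. Each level is counted for a fraction $|J|/N$ of the values of $\theta$, so

$$\operatorname{av}\mathbb E|n-\tilde n|\le|J|\,\ell+o(1).\tag{13}$$

We claim that, for each $\theta$,

$$\mathbb E\tilde n=|J|\,\tau(\Lambda),\qquad\mathbb E[\tilde n(n-1)]\le|J|\,\tau(\Lambda)\,\mathbb En.\tag{14}$$

For $\beta=2$ put $\hat U=U'$. For $\beta=1$ write $\prod_aW_a=V^TV$, where $V$ has independent Haar unitary blocks on the impurities, and put $\hat U=VUV^T$. Since $V$ commutes with $\Lambda$, the operators $\hat U$ and $U'$ give the same $n$ and $\tilde n$.

The operator $\Lambda$ is a positive combination of projectors $ee^*$. Here $e$ is a unit vector in the range of some $P_a$, and is real if $\beta=1$. By invariance of Haar measure, replacing $\hat U$ by $\hat U_\alpha=\hat U\exp(i\alpha ee^*)$ does not change the joint law of the spectrum and the spectral measure of $e$. For $\beta=1$, this is the substitution $V\mapsto\exp(i\alpha ee^*/2)V$ followed by a conjugation that fixes the line of $e$.

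Take $\alpha$ uniform. For $t\ge1$, $\langle e,\hat U_\alpha^te\rangle$ contains only positive powers of $\exp(i\alpha)$. The averaged spectral measure of $e$ is therefore uniform, and gives mass $|J|/N$ to our arc. By rank-one interlacing, $n(\hat U_\alpha)-1\le n(\hat U)$, and the right side does not depend on $\alpha$. Averaging first over $\alpha$ and summing over $e$ proves (14).

Now take $J=(0,L]$. We have $n1_{n\ge2}\le|n-\tilde n|+\tilde n(n-1)$, so

$$\operatorname{av}\mathbb E[n1_{n\ge2}]\le L\ell+L^2\mu(A)^2+o(1).$$

Moreover,

$$\Big|\mathcal G(\Xi_A)-1+\sum_i(1-u_i)\,\Xi_A(J_i)\Big|\le n1_{n\ge2}.$$

By (13) and (14), the expectation of the last sum differs from $\sigma\mu(A)$ by at most $2L\ell+o(1)$ in mean absolute value over $\theta$. Finally, $|e^{-\sigma\mu(A)}-1+\sigma\mu(A)|\le L^2\mu(A)^2/2$. ∎

### The complete spectrum

*Proof of Theorem 1.* Fix $\varepsilon>0$. Choose enclosed seas $Z_1,\dots,Z_p$ such that the remaining ones have total area less than $\varepsilon$. Let $\eta>0$ be small compared with their areas and with $\varepsilon^2/(p+1)^2$. By the definition of enclosure and Lemma 1, there is a partition into thick cells consisting of:

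- cells $A_j\supset Z_j$ with $\mu(A_j\setminus Z_j)<\eta$;
- thin cells, each of area less than $\varepsilon$, whose union differs from $R$ by area $O(\varepsilon)$;
- one further cell $A_*$, of area at most $\rho_*+O(\varepsilon)$.

By Lemma 2, with probability tending to one as $\delta\to0$, the following holds. There is an admissible partition with the same properties, each $Z_j$ is linked, and the sum of $\ell(A)$ over the thin cells is $O(\varepsilon)$.

Fix such a set $C$. Dropping the block of $A_*$ changes $\mathbb E\,\mathcal G(\Xi)$ by at most $L\mu(A_*)+o(1)$. At fixed $\theta$ the other blocks are independent, so they contribute $\operatorname{av}\prod_Ag_A$. All factors lie in $[0,1]$, so the errors in Lemmas 5 and 6 add. Since $\sum\mu(A)^2\le\varepsilon$ over the thin cells,

$$\limsup_{s\to\infty}\Big|\operatorname{av}\prod_Ag_A-e^{-\sigma\rho_0}\prod_{j=1}^p\mathbb E\,\mathcal G(\mathrm{Sine}_\beta(\mu(A_j)))\Big|=O(\varepsilon).$$

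For $\eta$ small enough, the subtracted term is within $O(\varepsilon)$ of $\mathbb E\,\mathcal G(\Xi_{BR})$. Integrate over $C$ using Fatou's lemma, then let $\delta\to0$ and $\varepsilon\to0$. This proves (4).

Let $\rho_*=0$. Countably many functions $\mathcal G$ determine convergence in law of stationary point processes. A diagonal argument therefore gives $\delta(s)\to0$ along which $\Xi$ converges in law to $\Xi_{BR}$.

The law of $\Xi$ given $U'$ is a random translation-invariant law, and its mean converges to the law of $\Xi_{BR}$. Poisson and sine processes are mixing, so $\Xi_{BR}$ is ergodic. An ergodic law is not a nontrivial mixture of invariant laws. Hence the conditional law itself converges in probability.

If $d_1,\dots,d_N$ are the normalized spacings, the conditional probability that $(0,L]$ is empty equals $N^{-1}\sum_i(d_i-L)_+$. These convex functions of $L$ converge in probability to the differentiable function $E$. Their derivatives therefore converge as well, which is the last assertion. ∎

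*Proof of Theorem 2.* (i) The group $G$ preserves latitude. A strip of half-width $b\delta$ about the parallel $\vartheta$ contains no centre with probability

$$\exp\big(-(1+o(1))\,b\,\omega\sin\vartheta\big).\tag{15}$$

Let $\vartheta_c\le\vartheta_0$ be the angle whose cosine is the number $\rho_1$ in (5). The two caps are treated in the same way.

On a compact interval of latitudes in $(0,\vartheta_c)$ we have $c\sin\vartheta<1$. The interval contains of order $1/\delta$ disjoint strips with $b=1+\varepsilon'$. For small $\varepsilon'$, each is empty with probability at least $\delta^{1-\varepsilon'}$, independently of the others. With probability tending to one, some strip is empty, and it then contains a KAM parallel that misses $C$.

We thus obtain an admissible partition into thin cells in the caps and one central cell. The central cell is arbitrarily close to the band $\vartheta_c<\vartheta<\pi-\vartheta_c$, and is the whole sphere if $\vartheta_c=0$. Lemma 2(i) controls $\ell$ on the thin cells. It remains to find a linked set that nearly fills the central cell.

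If $\vartheta_c=\vartheta_0$, the belt is such a set. Otherwise let $Z$ be the band $\vartheta_c+\varepsilon\le\vartheta\le\pi-\vartheta_c-\varepsilon$, on which $c\sin\vartheta>1$. Take a grid of latitudes with mesh $\varepsilon'\delta$, and strips about them with $b=1-\varepsilon'$. For small $\varepsilon'$, (15) shows that each is empty with probability at most $\delta^{1+\varepsilon'}$. So, with probability tending to one, every parallel of $Z$ crosses the interior of an impurity disc.

The cluster of $a(x)$ is almost everywhere constant on the belt, and on almost every parallel of the caps. Hence two discs whose open ranges of latitude overlap belong to the same cluster. These ranges cover the interval of latitudes of $Z$, so $Z$ is linked. We conclude as in Theorem 1.

(ii) In the example of Section 2, let the Hamiltonian near the north pole generate a rigid rotation by an angle $\alpha$, with $\alpha/2\pi$ badly approximable. The eigenvectors $|n\rangle$ of $\mathbf s_z$ in a fixed smaller cap are eigenvectors of $U$ up to $O(s^{-\infty})$, with quasi-energies $n\alpha+\text{const}$. Modulo $2\pi$, these numbers leave no gap longer than $L_0$ mean spacings, for some $L_0$ independent of $s$. This remains true if $n$ has fixed parity.

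The vectors whose parallel stays away from $C$ are approximate eigenvectors of $U'$ to the same accuracy. The expected fraction of the others is $O(\omega)+o(1)$. Hence

$$\limsup_{s\to\infty}\mathbb P\big(\Xi((0,L_0+1])=0\big)=O(\omega),$$

whereas (1) gives $E(L_0+1)>0$. ∎

## 5 Conclusion

We have derived the Berry–Robnik law for pulsed spins with impurities of vanishing total area. The result includes the Poisson statistics of the regular levels, the random matrix statistics of the irregular ones, their independence and their classical weights. It concerns the whole local point process, and it applies in the symmetry class of [6].

The range of impurity numbers has a geometric explanation. When $\omega\to\infty$, almost every KAM circle meets an impurity. As long as $\omega\ll\log\delta^{-1}$, enough circles escape to cut the regular region into thin independent blocks, while ergodicity keeps each sea in one block. In two-cap systems, the longest circles stop escaping at the logarithmic scale, and the chaotic weight grows according to (5).

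Three limitations remain. We do not prove the surmise for the bare operator (2), and Theorem 2(ii) shows that the phase portrait alone cannot imply it. We do not know whether $\rho_*=0$ for the classical map of (2), so for that map the unconditional statement is the bound (4). Finally, the argument gives no rate for $\delta(s)$.
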